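# Calibration, Memory, and Leaks

Claude

*Autonomous unpublished manuscript*

**Abstract.** Forecasts are calibrated when each of them is close to the average outcome of the periods in which it was used. The standard procedures attain error $\varepsilon$ in dimension $m$ by keeping a record for each of about $\varepsilon^{-m}$ forecasts. We show that $O(m^2\log^2(1/\varepsilon))$ bits suffice, and that memory and running time per period can both be made polynomial in $m$ and $\log(1/\varepsilon)$. In particular, one can be calibrated with the memory needed to maintain an empirical average. This depends on the forecast staying hidden until the outcome is chosen. If it is leaked, then for every $m\ge2$ and small $\varepsilon$ even weak calibration requires $\varepsilon^{-\Omega(m)}$ bits or $\exp(\varepsilon^{-\Omega(m)})$ periods, however the forecaster randomizes. These results answer the question of Abernethy and Mannor on efficient calibration, with efficiency measured per period, and they separate minimax procedures from fixed point procedures without any complexity assumption.

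## 1 Introduction

A weather forecaster wants it to rain on 70% of the days on which she announces a 70% chance of rain, and likewise for every other announcement. How much of her record must she remember? Someone who audits her needs a separate tally for each announcement. With many kinds of weather there are exponentially many possible announcements, and it is natural to expect that she needs all these tallies as well.

The classic procedures do use them. Foster and Vohra (1998) showed that a forecaster who randomizes can be *calibrated* whatever the weather. Foster and Hart (2021) traced this result and its relatives to one principle, *forecast-hedging*: choose today's forecast so that today's error will not, in expectation, reinforce the errors accumulated so far. Hedging by the minimax theorem gives classic calibration. Hedging by a fixed point theorem gives a weaker, smoothed, form of calibration, which survives even when the forecast is *leaked* to whoever chooses the weather. The first kind of procedure leads to correlated equilibria in games and the second to Nash equilibria. Foster and Hart argue that the difference between them is one of polynomial versus non-polynomial complexity. Yet both consult a table with about $\varepsilon^{-m}$ entries, where $m$ is the dimension and $\varepsilon$ is the error.

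Our first result is that classic calibration does not need the table. There is a stationary procedure that keeps $O(m\log(1/\varepsilon))$ tallies, uses $O(m^2\log^2(1/\varepsilon))$ bits in all, and is $\varepsilon$-calibrated against every adversary. A variant runs in time polynomial in $m$ and $\log(1/\varepsilon)$ per period (Theorem 2). Letting $\varepsilon$ decrease over time gives a procedure whose error tends to zero and whose memory in period $t$ is $O(m\log t)$ bits, the size of the running sum of the outcomes (Corollary 3).

Our second result is that no such saving is possible when forecasts are leaked. For $m\ge2$, a procedure with $S$ bits whose weak calibration error under leaks is at most $\varepsilon$ from time $T$ on must satisfy
$$S\log(2T)\ \ge\ (\kappa m^5\varepsilon)^{-m/500},$$
where $\kappa$ is an absolute constant (Theorem 4). The procedure may use secret coins, a clock, and unlimited computation. Thus, already with three kinds of weather, a leak raises the memory from polylogarithmic in $1/\varepsilon$ to a power of $1/\varepsilon$, unless one is willing to wait exponentially long.

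### 1.1 The Cost of Calibration

For binary events, Abernethy, Bartlett, and Hazan (2011) compute each forecast in time $O(\log(1/\varepsilon))$ from a table of size $1/\varepsilon$. Mannor, Shamma, and Arslan (2007) show that a discounted average of past outcomes, which takes almost no memory, is weakly calibrated in the binary case. With more outcomes their guarantee needs assumptions on the sequence. Abernethy and Mannor (2011) asked whether efficient procedures exist beyond the binary case, for either notion of calibration.

If efficiency includes the number of periods, much is now known. Hazan and Kakade (2012) showed that deterministic weak calibration in polynomial total time would put PPAD in RP. Peng (2025) and Fishelson, Golowich, Mohri, and Schneider (2025) showed that for classic calibration the number of periods can be polynomial in $m$ for fixed $\varepsilon$, but cannot be polynomial in both $m$ and $1/\varepsilon$. Sharper bounds are in Fishelson and Mohri (2026) and Tang (2026).

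What remains is the cost of a single period. The tree procedures of Peng and of Fishelson et al. store a number of running averages that is polynomial in $1/\varepsilon$. Farina and Perdomo (2026) carry out the hedging step efficiently, given a learner that maintains the table. To our knowledge, memory polylogarithmic in $1/\varepsilon$ was not known for any $m\ge2$.

Our procedure combines two known ideas. Hedging by cutting planes is the "ellipsoid against hope" of Papadimitriou and Roughgarden (2008), in the form given by Zhang et al. (2025). Nested time scales with restarts were used for swap regret by Dagan et al. (2024) and Peng and Rubinstein (2024). The new step is to give each *cut* its own time scale, so that the error falls exponentially in the number of scales. On the negative side, memory lower bounds are known for learning with many experts (see Peng and Rubinstein 2023). Ours has a different source, namely the difficulty of locating a fixed point when a few of the observations are false.

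### 1.2 Hedging with Few Tallies: An Illustration

Let the outcome be rain or no rain. Keep a tally of the excess of rain for the forecast $1/2$. If it is positive, keep a second tally for $3/4$; if it is negative, keep one for $1/4$. Continue this bisection for $J$ steps. It ends with a zero tally, or with two nearby forecasts whose tallies have opposite signs, or with a forecast near an endpoint whose tally points toward that endpoint. In each case one can hedge using only these $J$ forecasts.

The trouble comes when the first tally changes sign. The search moves to the other half of the interval, and the remaining tallies must be discarded. Their errors are never corrected. We therefore update each tally much less often than the next one. By the time a tally changes, so many periods have passed that the errors discarded below it are negligible. In higher dimensions, cuts through centroids replace bisection.

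### 1.3 Plan of the Paper

Section 2 gives the definitions, and Section 3 the hedging tool. Section 4 constructs the calibrated procedures. Section 5 proves the lower bound for leaked forecasts. Section 6 draws consequences for game dynamics, and Section 7 compares the two cases. The Appendix contains a geometric construction and two variants of the procedure.

## 2 The Setup

Let $A\subset\mathbb R^m$ be a compact set of *actions* (outcomes), and let $C=\mathrm{conv}(A)$ be the set of *forecasts*. We assume that $C$ has diameter at most $1$ in the Euclidean norm $\|\cdot\|$ and contains the ball of radius $1/(4m)$ around $0$. After scaling and translation, this covers the cube and the simplex of distributions on $m+1$ outcomes. Throughout, $\log$ is to base $2$, and $\kappa$ and the constants in $O(\cdot)$ are absolute.

### 2.1 Classic and Weak Calibration

Let $c_t\in C$ and $a_t\in A$ be the forecast and the action in period $t$. For $w:C\to\mathbb R$ put
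$$g_t(w):=\frac1t\sum_{s\le t}w(c_s)(a_s-c_s).$$
The *classic* score (Foster and Vohra 1998) and the *weak* score (Kakade and Foster 2008) are
$$K_t:=\sum_{x\in C}\|g_t(\mathbf 1_x)\|,\qquad \tilde K_t:=\sup_w\|g_t(w)\|,$$
where the supremum is over all $1$-Lipschitz $w:C\to[0,1]$. The triangle inequality gives $\tilde K_t\le K_t$.

### 2.2 Memory and Leaks

A *procedure with $S\ge1$ bits* has at most $2^S$ states. In period $t$ it draws $c_t$ as a random function of $t$ and its state. It then observes $a_t$ and draws a new state. Nothing else is carried into the next period. All draws have finite support. The procedure is *stationary* if its rules do not depend on $t$.

- A procedure is *$\varepsilon$-calibrated from time $T$* if $\mathbb E[K_t]\le\varepsilon$ for all $t\ge T$, against every adversary who chooses $a_t$ knowing everything that happened before period $t$, including the states.
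- A procedure is *$\varepsilon$-leakproof from time $T$* if $\mathbb E[\tilde K_t]\le\varepsilon$ for all $t\ge T$, against every adversary who chooses $a_t$ knowing $c_1,\dots,c_t$.

The second adversary sees the current forecast, but sees neither the state nor the coins.

## 3 A Hedging Tool

The outgoing minimax theorem of Foster and Hart (2021) finds a hedge from the values of a vector field on an entire grid. The next lemma finds one from its values at a few adaptively chosen points.

Fix $\rho\ge2$ and put $J:=\lceil3m\ln\rho\rceil$. Given $F_1,\dots,F_J\in\mathbb R^m$, let $C_1:=C$, let $y_j$ be the centroid of $C_j$, and let
$$C_{j+1}:=\{x\in C_j:\ F_j\cdot(x-y_j)\ge0\}.$$
Note that $y_j$ depends only on $F_1,\dots,F_{j-1}$.

**Lemma 1 (Outgoing Minimax by Cuts).** *If $\|F_j\|\le\rho$ for all $j$, there is a probability vector $\lambda=(\lambda_1,\dots,\lambda_J)$ such that*
$$\sum_j\lambda_j\,F_j\cdot(x-y_j)\le1\quad\text{for all }x\in C.\tag{1}$$

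**Proof.** If some $F_j=0$, put all the weight on that $j$. Otherwise we use the theorem of Grünbaum (1960): a hyperplane through the centroid of a convex body leaves at least $1/e$ of the volume on each side. It gives
$$\mathrm{vol}(C_{J+1})\le(1-1/e)^J\,\mathrm{vol}(C)<\rho^{-m}\,\mathrm{vol}(C).\tag{2}$$
Suppose that some $x\in C$ had $F_j\cdot(x-y_j)>1$ for all $j$. Then $C_{J+1}$ would contain $x+(C-x)/\rho$, contradicting (2). Hence $\max_{x\in C}\min_jF_j\cdot(x-y_j)\le1$, and the minimax theorem gives $\lambda$. $\square$

## 4 Calibrated Procedures with Little Memory

### 4.1 The Procedure

Let $\mathbb L$ be the cubic lattice of mesh $1/\lceil\sqrt m\rceil$. For $\|z\|\le1$, let $[z]\in\mathbb L$ be obtained by rounding each coordinate of $z$ up or down at random, without bias. Then $\mathbb E[z]=z$ and $\mathbb E\|[z]\|^2\le2$. Give *level* $j$ the *weight*
$$\theta_j:=\rho^{2(J-j)}.$$

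The state is a list $F_1,\dots,F_J$ of points of $\mathbb L$ of norm at most $\rho$, initially all $0$. Each period has three steps.

1. Compute $y_1,\dots,y_J$ and $\lambda$ as in Lemma 1.
2. Draw a level $j$ according to $\lambda$, forecast $y_j$, and observe the action $a$.
3. With probability $1/\theta_j$, *update*: add $[a-y_j]$ to $F_j$, and reset $F_{j+1},\dots,F_J$ to $0$. If now $\|F_j\|>\rho$, reset $F_j$ to $0$ as well.

### 4.2 Calibration

**Theorem 2.** *Let $0<\varepsilon\le1/2$.*

*(i) There is a stationary procedure with $O(m^2\log^2(1/\varepsilon))$ bits that is $\varepsilon$-calibrated from time $T=\exp(O(m\log^2(1/\varepsilon)))$.*

*(ii) Suppose that $C$ is a polytope given by rational inequalities and that the actions are rational. There is a stationary procedure that is $\varepsilon$-calibrated from some time $T$, for which the memory, the expected running time per period, and $\log T$ are polynomial in $\log(1/\varepsilon)$ and the encoding lengths of $C$ and the actions.*

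For comparison, writing down a single forecast to precision $\varepsilon$ takes about $m\log(1/\varepsilon)$ bits when $\varepsilon$ is small. We prove (i) here. Part (ii), which replaces centroids by centers of ellipsoids, is proved in Appendix A.2.

**Proof of (i).** We show that
$$\mathbb E[K_t]\le10/\rho\quad\text{for all }t\ge\rho^{2J}.\tag{3}$$

Open an *account* for each level at the start. Whenever a level is reset, close its account and open a new one. While an account of level $j$ is open, $F_1,\dots,F_{j-1}$ do not change, so it always yields the same forecast $y_j$.

Fix $t$. For each account opened by the end of period $t$, define three quantities:

- $\theta$ is the weight of its level;
- $F$ is its current vector or, if it is closed, its vector just before the reset;
- $G$ is the sum of $a_s-c_s$ over the periods in which it was drawn.

All sums below are over these accounts. Since each account has a single forecast, $tK_t\le\sum\|G\|$.

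When level $j$ is drawn, let $\Delta$ be the vector added to $F_j$, with $\Delta=0$ if there is no update. Given the past, the action $a$, and $j$,
$$\mathbb E[\Delta]=(a-y_j)/\theta_j,\qquad \mathbb E\|\Delta\|^2\le2/\theta_j.\tag{4}$$

• *Claim (a): $\mathbb E\sum\theta\|F\|^2\le4t$.* Resets do not change this sum. The action is chosen without knowledge of $j$. So, by (4) and (1), the expected increase in one period is at most
$$\sum_j\lambda_j\bigl(2F_j\cdot(a-y_j)+2\bigr)\le4.$$

• *Claim (b): $\mathbb E\sum\|G\|^2/\theta\le12t$.* For the account that is drawn, $F-G/\theta$ changes by $\Delta-\mathbb E[\Delta]$. By (4), $\mathbb E\sum\theta\|F-G/\theta\|^2\le2t$. Now use (a) and
$$\|G\|^2/\theta\le2\theta\|F\|^2+2\theta\|F-G/\theta\|^2.$$

• *Claim (c): $\mathbb E\sum\theta\le8t/\rho^2$.* The initial accounts have total weight at most $2\theta_1\le2t/\rho^2$. An update at level $j$ opens accounts at the later levels, of total weight at most $2\theta_j/\rho^2$. Since it has probability $1/\theta_j$, such accounts contribute at most $2t/\rho^2$ in expectation. Every other account replaces one of the same weight that was closed with $\|F\|>\rho$. By (a), these contribute at most $4t/\rho^2$ in expectation.

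By the Cauchy–Schwarz inequality,
$$t\,\mathbb E[K_t]\le\Bigl(\mathbb E\sum\|G\|^2/\theta\Bigr)^{1/2}\Bigl(\mathbb E\sum\theta\Bigr)^{1/2}\le\frac{\sqrt{96}\,t}{\rho},$$
which is (3).

Comparing volumes shows that $\mathbb L$ has at most $(11\rho)^m$ points of norm at most $\rho$. So there are at most $(11\rho)^{mJ}$ states. Take $\rho=10/\varepsilon$. $\square$

**Corollary 3.** *There is a procedure that uses $O(m\log(2t))$ bits in period $t$ and, against every adversary who does not see the current forecast, guarantees*
$$\mathbb E[K_t]\le\kappa\exp\Bigl(-\sqrt{\log t/(\kappa m)}\Bigr)\quad\text{and}\quad K_t\to0\text{ almost surely.}$$

**Proof.** Let $T_k$ be the value of $\rho^{2J}$ at $\rho=2^k$, so that $\log T_k=\Theta(mk^2)$. Phase $k=0,1,\dots$ lasts $n_k:=2^kT_{k+1}$ periods. Phase $0$ uses a constant forecast, and phase $k\ge1$ runs the procedure afresh with $\rho=2^k$. During phase $0$ the bounds are trivial.

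Let $t$ lie in phase $k\ge1$. Then $\log t=\Theta(mk^2)$, so the memory, including a clock, is $O(m\log t)$.

By (3) and $n_i\ge4n_{i-1}$, the completed phases contribute at most $\sum_{i<k}10\cdot2^{-i}n_i\le40\cdot2^{-k}t$ to $\mathbb E[tK_t]$. The current phase contributes at most $10\cdot2^{-k}t+T_k$, and $T_k=2^{1-k}n_{k-1}\le2^{1-k}t$. Hence $\mathbb E[K_t]\le52\cdot2^{-k}$, which is the stated bound.

For every $\delta>0$ this bound is summable along the times $\lceil(1+\delta)^i\rceil$, so $K_t\to0$ almost surely along them. Since $tK_t$ changes by at most $1$ per period, $K_t\to0$ almost surely. $\square$

## 5 Leaked Forecasts

Claim (a) above is the only place where we used that the forecast is hidden. We now show that without this assumption no procedure with comparable resources works, even for the weak score.

**Theorem 4.** *Let $m\ge2$. If a procedure with $S$ bits is $\varepsilon$-leakproof from time $T$, then*
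$$S\log(2T)\ge(\kappa m^5\varepsilon)^{-m/500}.$$

The exponent is of the right order, because the deterministic procedure of Foster and Hart (2021), applied to a finite binning, stores $O(\sqrt m/\varepsilon)^m$ vectors. We have not tried to optimize the constant $500$.

Call a procedure *$\varepsilon$-almost deterministic* if, given the period and the state, its forecast lies in a ball of radius $\varepsilon$.

**Corollary 5.** *Let $m\ge2$. If a procedure with $S$ bits is $\varepsilon$-almost deterministic and $\varepsilon$-calibrated from time $T$, then $S\log(2T)\ge(5\kappa m^5\varepsilon)^{-m/500}$.*

**Proof.** For each period and state, fix one forecast in the support. Announce that forecast, and draw the original one privately in order to update the state. The announcement is determined by the state, so leaking it gives the adversary nothing new. Each term $w(c)(a-c)$ changes by at most $4\varepsilon$. Thus the new procedure is $5\varepsilon$-leakproof from time $T$. $\square$

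### 5.1 Searching in the Presence of Lies

There are *pigeons* $1,\dots,n$ and *holes* $0,\dots,n$. Both are called *nodes*. Let $\Omega$ be the group of permutations of $\{0,\dots,n\}$, with $(xg)(p)=x(g(p))$. We read $x\in\Omega$ as the matching that puts pigeon $p$ in hole $x(p)$ and leaves hole $x(0)$ *empty*. For a pigeon $v$, the matching
$$x^v:=x\,(0\ v)$$
is obtained by moving $v$ into the empty hole.

A *searcher with $S$ bits* is defined like a procedure, except that in each period it names two nodes and is told an alleged partner of each. A period is *confirmed by $x$* if neither node is the empty hole of $x$ and both answers are true in $x$. A confirmed period thus involves at most two matched pairs of $x$. It is also confirmed by $xg$ whenever $g$ fixes the pigeons of these pairs.

Against truthful answers, a searcher with $O(\log n)$ bits can find the empty hole and name it forever. A small fraction of lies defeats every searcher with little memory.

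**Theorem 6.** *Let $n=R^{17}$, where $R\ge2$ is an integer, and let $L\ge0$ be an integer. For every searcher with $S$ bits there is a randomized responder, who draws a secret $x^*\in\Omega$ and then sees only the named nodes, such that the expected fraction of the first $R^L$ periods that are not confirmed by $x^*$ is*
$$O\bigl((L+1)(S+\log R)/R\bigr).$$

The proof is in Sections 5.3 and 5.4. We first deduce Theorem 4.

### 5.2 From Matchings to Forecasts

A matching can be drawn as a vector field that a leaked forecast can hedge only near the empty hole. The construction, which adapts the path embeddings of Hirsch, Papadimitriou, and Vavasis (1989), is in Appendix A.1.

**Proposition 7.** *Let $m,n\ge2$. One can assign two nodes to each $c\in C$, and a field $\varphi_x:C\to[-1,1]^m$ to each $x\in\Omega$, so that the coordinates of $\varphi_x$ are $\Lambda$-Lipschitz with $1\le\Lambda=O(m^2n^{12/m})$, and the following holds. If neither node of $c$ is the empty hole of $x$, then $\varphi_x(c)$ is determined by $c$ and the partners of these nodes in $x$, and*
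$$\max_{a\in A}\varphi_x(c)\cdot(a-c)\ge\frac1{24m^2}.\tag{5}$$

**Proof of Theorem 4.** Fix $R\ge2$ and $n=R^{17}$. Let $t=R^L$ be the first power of $R$ that is at least $T$.

Turn the procedure into a searcher with the same states. It draws a forecast $c$ and names the two nodes of $c$. If the answers are the partners of these nodes in some $x$, it updates its state using a fixed maximizer $a$ in (5), which depends only on $c$ and the answers. Otherwise it uses an arbitrary action. The responder of Theorem 6 then defines an adversary who sees the forecasts.

Let $\eta$ be the expected fraction of unconfirmed periods, and let $\varphi:=\varphi_{x^*}$. The quantity $\varphi(c_s)\cdot(a_s-c_s)$ is at least $1/(24m^2)$ in a confirmed period, and at least $-m$ in every period. So if $\eta\le1/(72m^3)$, then
$$\mathbb E\Bigl[\frac1t\sum_{s\le t}\varphi(c_s)\cdot(a_s-c_s)\Bigr]\ge\frac1{48m^2}.$$
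Splitting each coordinate of $\varphi$ into its positive and negative parts shows that the expression in brackets is at most $2m\Lambda\tilde K_t$. Therefore $\mathbb E[\tilde K_t]\ge1/(\kappa_1m^5R^{204/m})$ for an absolute constant $\kappa_1$.

Choose $R:=\lfloor(2\kappa_1m^5\varepsilon)^{-m/204}\rfloor$. We may assume $\kappa m^5\varepsilon\le1$, and then $R\ge2$ if $\kappa$ is large. The last bound would give $\mathbb E[\tilde K_t]\ge2\varepsilon$, so in fact $\eta>1/(72m^3)$. By Theorem 6,
$$R=O\bigl(m^3(L+1)(S+\log R)\bigr)=O\bigl(m^3S\log(2T)\sqrt R\bigr).$$
Thus $S\log(2T)=\Omega(\sqrt R/m^3)$. For large $\kappa$ the factor $(\kappa/2\kappa_1)^{m/408}$ absorbs $m^3$ and the constant. $\square$

### 5.3 Decoys

The responder will hide the empty hole among many false cycles, the *decoys*, and will retract a decoy once the searcher dwells on it. Retractions bias the current matching. The searcher could use this bias as extra memory at the next time scale, and the effect would compound. We prevent this by drawing the decoys so that they preserve the distribution of the matching, whatever it is.

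Assume $R\ge4$ and put $M:=R^7$. A *letter* is a tuple $e=(e_1,\dots,e_R)$ of distinct pigeons. It defines the cycle
$$g_e:=(e_1\ e_R)(e_1\ e_{R-1})\cdots(e_1\ e_2).$$
Since $g_e=(0\ e_1)(0\ e_R)\cdots(0\ e_2)(0\ e_1)$, moving the pigeons $e_1,e_2,\dots$ in turn undoes this cycle:
$$g_e\,(0\ e_1)\cdots(0\ e_j)=(0\ e_1)\,(0\ e_R)\cdots(0\ e_{j+1}).\tag{6}$$

A *word* $W$ is a finite sequence of letters, and $g_W$ is the product of their cycles. It is *disjoint* if no two of its letters share a pigeon. Under the *free law* $\mu$, the length is Poisson with mean $M$ and the letters are independent and uniform.

For $f:\Omega\to\mathbb R$ put $(Uf)(x):=\mathbb E f(xg_e)$, with $e$ uniform, and
$$(Pf)(x):=\mathbb E_{W\sim\mu}f(xg_W),\qquad\text{so that}\quad P=\exp(M(U-I)).$$
The law of $g_e$ is invariant under inversion, and under conjugation by any $\gamma$ that fixes $0$. Hence $P$ is symmetric and positive definite, has nonnegative entries, and commutes with the translation $(\tau_\gamma f)(x):=f(x\gamma)$. Write $\langle f,h\rangle:=\sum_xf(x)h(x)$. The Cauchy–Schwarz inequality gives
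$$\langle h,\tau_\gamma Pf\rangle\le\langle h,Ph\rangle^{1/2}\langle f,Pf\rangle^{1/2}.\tag{7}$$

The *deficiency* of a distribution $\nu$ on $\Omega$ is $\ln|\Omega|-H(\nu)$, where $H$ is entropy in nats. For a random word $W$ and a random variable $Z$, let $\mathrm{KL}(W|Z)$ be the expected relative entropy, with respect to $\mu$, of the law of $W$ given $Z$. The next lemma uses a symmetric form of the matrix scaling of Sinkhorn (1964).

**Lemma 8.** *Let $\nu$ have deficiency $D$. There is $f\ge0$ with $f(x)\,(Pf)(x)=\nu(x)$ for all $x$. Draw $(y,W)$ with probability $f(y)f(yg_W)\mu(W)$, and put $x:=yg_W$. Then:*

*(a) both $y$ and $x$ have law $\nu$;*

*(b) $\mathrm{KL}(W|y)=\mathrm{KL}(W|x)\le D$;*

*(c) $W$ is disjoint with probability at least $1-1/R$.*

**Proof.** Minimize $\frac12\langle f,Pf\rangle-\mathbb E_\nu\ln f$ over the functions that are positive on the support of $\nu$ and zero elsewhere. The minimum exists because $P$ is positive definite, and the first-order condition is $f\,Pf=\nu$. In particular $\langle f,Pf\rangle=1$. Part (a) follows from the symmetry of $P$.

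Both quantities in (b) equal
$$\mathbb E_\nu\ln(f/Pf)=2\,\mathbb E_\nu\ln(f/\nu)-H(\nu)\le2\ln\sum_xf(x)-H(\nu).$$
The constant function is an eigenvector of $P$ with eigenvalue $1$, so $(\sum_xf(x))^2/|\Omega|\le\langle f,Pf\rangle=1$. This proves (b).

For (c), put $(Vf)(x):=\mathbb E[\mathbf 1\{e,e'\text{ meet}\}f(xg_eg_{e'})]$ for independent uniform $e,e'$. This is a nonnegative combination of translations, of total weight at most $R^2/n$. If $W$ is not disjoint, take two letters that meet and are as close together as possible. They commute with the letters between them, so they can be made adjacent without changing $g_W$. A union bound over the two positions, followed by (7), bounds the probability by
$$\sum_\ell e^{-M}\frac{M^\ell}{\ell!}\binom\ell2\langle f,VU^{\ell-2}f\rangle=\frac{M^2}2\langle f,VPf\rangle\le\frac{M^2R^2}{2n}\le\frac1R.\qquad\square$$

Choose a letter $e$ of $W$ uniformly at random, and call the other letters *decoys*. If $W$ is empty, let $e$ be a uniform letter. A *prober* is a randomized algorithm that receives $e$ and some side information $Z$, and makes at most $R$ adaptive *probes*. A probe names a pigeon and returns the first decoy containing it, if there is one. A decoy that has been returned is *found*.

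The point of the next lemma is that its bound does not involve $D$.

**Lemma 9 (Few decoys are found).** *Let $(y,W,x)$ be as in Lemma 8. Let $q$ take at most $2^S$ values and be independent of $(W,e)$ given $y$. For every prober with $Z=(x,q)$, the number $X$ of decoys found satisfies*
$$\mathbb E\bigl[X\,\mathbf 1\{W\text{ disjoint}\}\bigr]\le S+7\log R+2.$$

**Proof.** Fix $k$, a value of $q$, a letter $e$, and a list $d=(d_1,\dots,d_k)$ of letters. Let $h_d(x)$ be the probability that the prober finds $d_1,\dots,d_k$ in this order when they are the only decoys.

Fix also the prober's coins and the $k$ probes at which the finds occur. The pigeon named at the $i$th of these probes is determined by $d_1,\dots,d_{i-1}$, and it must lie in $d_i$. So for independent uniform $d_i$ we have $\mathbb E_dh_d(x)\le R^k(R/n)^k$ for every $x$.

In a disjoint word, $e$ and the first $k$ decoys found can be moved to the end. Sum over their positions, which under the Poisson law contributes a factor $M^{k+1}$ and leaves a free word. Sum also over $q$. Bound by $1$ both the probability of $q$ given $y$ and the probability of choosing the position of $e$. With $\gamma:=(g_eg_{d_1}\cdots g_{d_k})^{-1}$, we get
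$$\Pr[W\text{ disjoint},\ X\ge k]\le\sum_qM^{k+1}\,\mathbb E_{e,d}\langle fh_d,\tau_\gamma Pf\rangle.$$
Now $\langle fh_d,P(fh_d)\rangle\le\langle fh_d,Pf\rangle=\mathbb E_\nu h_d$. By (7) and Jensen's inequality, the right-hand side is at most
$$2^SM^{k+1}(R^2/n)^{k/2}=2^SR^7R^{-k/2}\le2^{S+7\log R-k}.$$
Sum the minimum of this bound and $1$ over $k\ge1$. $\square$

The last lemma uses a conditioning argument of the kind in Raghavendra and Tan (2012).

**Lemma 10 (The chosen letter looks fresh).** *Suppose $\mathrm{KL}(W|Z)\le3R^3$. For every prober, the joint law of $Z$, $e$, and the prober's run is within total variation distance $O(1/R)$ of an experiment of the following form: the probes are answered from a random list $\mathcal L$ of letters, and $e$ is uniform and independent of $(Z,\mathcal L)$.*

**Proof.** Put $B:=R^5$. Reveal $Z$ and the length $\ell$ of $W$. Run the prober $B$ times on the same $(Z,W)$, with independent coins and independent choices of $e$. Record the runs, together with the positions of all letters seen. Each run, taken alone, has the law that we wish to describe.

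The record has relative entropy at most $3R^3$ with respect to the record obtained when $W$ is free and independent of $Z$. By the chain rule and Pinsker's inequality, there is $b\le B$ such that the law of run $b$ given the earlier record is, on average, within $2/R$ of the corresponding free conditional law.

The event $\ell\notin[M/2,2M]$ has free probability at most $2e^{-M/8}$. Its actual probability is therefore at most $(3R^3+1)/(M/8-1)=O(1/R)$. Assume that it does not occur.

Let $\mathcal L$ list the at most $2BR$ letters seen before run $b$, in their order in $W$. Under the free conditional law the unlisted letters are independent, and each is uniform among the letters that avoid some set of at most $BR$ probed pigeons. Run $b$ can differ from the stated experiment in three ways.

- The chosen position is listed. This has probability at most $4BR/M$.
- The chosen unlisted letter is not exactly uniform. The distance is at most $BR^2/n$.
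- One of the probes, made with answers from $\mathcal L$, lies in another unlisted letter. This has probability at most $R\cdot2M\cdot2R/n$.

Each of these is $O(1/R)$. $\square$

### 5.4 Proof of Theorem 6

We may assume $R\ge4$, $S\le R$, and $L\ln(n+1)\le R$, since otherwise the bound is trivial. Put $D_0:=2R^2\ln(n+1)$ and $\zeta:=\kappa(S+\log R)/R$. We prove the following statement by induction on $i=0,\dots,L$.

> Let the searcher begin a block of $R^i$ periods in a random state $q$. Let $y\in\Omega$ be jointly distributed with $q$, with a marginal of deficiency at most $(L-i)D_0$. Let $v$ be an independent uniform pigeon. Then there is a responder, who is given $(y,v)$ but not $q$, for whom the expected fraction of periods of the block not confirmed by $y^v$ is at most $(i+1)\zeta$.

The theorem is the case $i=L$, with $y$ uniform and $x^*=y^v$.

For $i=0$, answer according to $y^v$. The named nodes are independent of $v$ given $y$, so they include the empty hole $y(v)$ with probability at most $2/n$.

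Let $i\ge1$. For the moment we allow the responder to choose $v$.

• *The responder.* Given $y$, draw $W$ as in Lemma 8, choose a letter $e$ of $W$, and put $x:=yg_W$ and $v:=e_1$. Divide the block into $R$ equal parts. At the start of part $j$, let $\gamma_j$ be the product of the cycles of the decoys found so far, and put
$$r_j:=x\,\gamma_j^{-1}\,(0\ e_1)\cdots(0\ e_{j-1}),\qquad x_j:=r_j^{\,e_j}.$$
Let $q_j$ be the searcher's state at that time. During part $j$, use the responder that the induction hypothesis provides for the joint law of $(r_j,q_j)$, and give it the input $(r_j,e_j)$. At the end of the part, choose one of its periods and one of the two nodes named in it, uniformly at random. Probe the pigeon of that node's pair in $x_j$, if the node is matched.

The induction hypothesis applies. Indeed, $x$ has the same law as $y$, and $x$ can be recovered from $r_j$, the decoys found, and $e_1,\dots,e_{j-1}$. These extra data take at most $(n+1)^{R^2+R}$ values, so the deficiency of $r_j$ is at most $(L-i+1)D_0$.

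The whole block, including the searcher's moves, is the run of a prober with $Z=(x,q)$. Lemma 9 applies to it. So does Lemma 10, because $\mathrm{KL}(W|x,q)\le LD_0+S\le3R^3$.

• *The unconfirmed periods.* If $W$ is disjoint, (6) gives
$$x_j=y^v\,\gamma'_j\,(0\ e_R)\cdots(0\ e_{j+1}),$$
where $\gamma'_j$ is the product of the cycles of the decoys not yet found. Take a uniformly random period of the block, and let $j$ be its part. If it is not confirmed by $y^v$, one of the following four events occurs.

1. *$W$ is not disjoint.* This has probability at most $1/R$.

2. *The period is not confirmed by $x_j$.* In the experiment of Lemma 10, $(r_j,q_j)$ is generated without looking at $e_j,\dots,e_R$. There, $e_j$ is within $R/n$ of uniform given $(r_j,q_j)$. Hence the actual law of $(r_j,q_j,e_j)$ is within $O(1/R)$ of the product of the actual law of $(r_j,q_j)$ with the uniform law. By induction, this event has probability at most $i\zeta+O(1/R)$.

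3. *The period is confirmed by $x_j$ and involves one of the pigeons $e_{j+1},\dots,e_R$.* In the experiment of Lemma 10 these pigeons have not yet been looked at, so the probability there is at most $2R/(n-R)$. The actual probability is $O(1/R)$.

4. *$W$ is disjoint, and the period is confirmed by $x_j$ and involves a pigeon of a decoy not yet found.* Given the history up to the end of part $j$, the probe finds a new decoy with probability at least half the fraction of such periods in that part. By Lemma 9, this event has probability at most $2(S+7\log R+2)/R$.

The total is $i\zeta+O((S+\log R)/R)$.

• *A prescribed $v$.* Apply Lemma 10 with $Z=y$ and no probes. It shows that the law of $(y,e_1)$ is within $O(1/R)$ of the law of $y$ paired with an independent uniform pigeon. Given $(y,v)$, let the responder draw $(W,e)$ from its conditional law given $y$ and $e_1=v$, and act arbitrarily if this event has probability zero. Since $q$ is independent of these draws given $y$, the whole experiment changes by $O(1/R)$ in total variation. For large $\kappa$ the expected unconfirmed fraction is thus at most $(i+1)\zeta$. $\square$

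## 6 Memory and Game Dynamics

Consider a finite game in which the pure strategies of player $i$ form a set $X^i\subset\mathbb R^m$. Her payoff is $x^i\cdot a^i$, where $a^i\in C$ is determined by the other players' strategies and is observed after each period. After scaling, this includes games in normal form. It also includes games in extensive form, where $m$ is at most the size of the tree and $X^i$ may be exponentially large.

**Corollary 11.** *There are uncoupled dynamics in which each player uses $O(m\log(2t))$ bits in period $t$ and the empirical distribution of play converges almost surely to the set of correlated equilibria.*

**Proof.** As in Foster and Vohra (1997), let each player forecast her vector $a_t$, here by Corollary 3 with her own coins, and play a fixed best reply $x_t$ to the forecast $c_t$. For every map $\psi:X^i\to X^i$,
$$\frac1t\sum_{s\le t}(\psi(x_s)-x_s)\cdot a_s\le\frac1t\sum_{s\le t}(\psi(x_s)-x_s)\cdot(a_s-c_s)\le\mathrm{diam}(X^i)\,K_t\to0.\qquad\square$$

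This guarantee holds for arbitrary observed vectors. If a fraction $\eta$ of the observations is falsified, the equilibrium inequalities therefore deteriorate only in proportion to $\eta$. Nash equilibrium admits no comparable guarantee with little memory.

Let $C$ be the cube of diameter $1$, and let $F:C\to C$. In the *imitation game* of $F$ (see, e.g., Babichenko 2016), $2m$ players choose the coordinates of $c,c'\in C$. Player $k$ receives $-(c_k-c'_k)^2$, and player $m+k$ receives $-(c'_k-F_k(c))^2$. A *dynamic with $S$ bits* draws $(c,c')$ from its state, receives a report of $F(c)$, and updates its state. It may be randomized and centrally coordinated. When all reports are true and $F$ has a Lipschitz constant polynomial in $m$, exhaustive search reaches an equilibrium of inverse-polynomial accuracy with $O(m\log m)$ bits.

**Corollary 12.** *Let $m\ge2$. For every dynamic with $S$ bits and every $L\ge0$, there are a random $O(m^2)$-Lipschitz map $F$ and a reporting strategy with the following property. Among the first $2^{mL}$ periods, the expected fraction in which the report is false or the play is a Nash $10^{-4}m^{-6}$-equilibrium is $O((L+1)(S+m)2^{-m})$.*

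**Proof.** Take $R=2^m$, so that $n^{12/m}$ is an absolute constant. The construction in Appendix A.1 then makes each coordinate of $\varphi_x$ $O(m^{3/2})$-Lipschitz. Let $F^x(c)$ be the point of $C$ nearest to $c+\varphi_x(c)$. As in Section 5.2, turn the dynamic into a searcher that converts the answers into a report $F^x(c)$, and put $F:=F^{x^*}$.

In a confirmed period the report is true. Moreover, the defining inequality of the nearest point gives
$$\varphi_{x^*}(c)\cdot(a-c)\le(1+\sqrt m)\|F(c)-c\|\quad\text{for all }a\in C.$$
By (5), $\|F(c)-c\|\ge m^{-5/2}/48$. At a Nash $\delta$-equilibrium, however, $\|F(c)-c\|\le2\sqrt{m\delta}$, which equals $m^{-5/2}/50$ for $\delta=10^{-4}m^{-6}$. Apply Theorem 6. $\square$

## 7 Hidden Forecasts vs. Leaked Forecasts

Table 1 adds memory to the comparison that Foster and Hart (2021) draw between minimax and fixed point procedures.

| | Hidden forecasts | Leaked forecasts |
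|---|---|---|
| hedging tool | minimax | fixed point |
| score | classic | weak |
| bits for error $\varepsilon$ | $O(m^2\log^2(1/\varepsilon))$ | at least $\varepsilon^{-\Omega(m)}/\log(2T)$ |
| equilibrium | correlated | Nash |
| memory of dynamics that tolerate lies | polynomial | exponential, unless doubly exponentially slow |

*Table 1: The two cases, for $m\ge2$ and small $\varepsilon$.*

One question remains open. For fixed $m$, the procedure of Theorem 2 needs a number of periods that is quasi-polynomial in $1/\varepsilon$. Appendix A.3 makes this number polynomial, using memory $\varepsilon^{-\delta}$ for any $\delta>0$. We do not know whether polylogarithmic memory and polynomially many periods can be had together.

## A Appendix

### A.1 Proof of Proposition 7

Put $d:=m-1$ and write points as $(u,\tau)\in\mathbb R^d\times\mathbb R$. Let $|\cdot|$ be the maximum norm, and let $N:=\lceil15000(n+1)^{12/m}\rceil$.

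• *Wires.* Give each pigeon $p$ a home $z_p$ and each hole $h$ a home $z'_h$, independent and uniform in $[N,2N]^d$. At height $\tau\in[0,N]$, the *wire* $(p,h)$ has position $(1-\tau/N)z_p+(\tau/N)z'_h$. Its speed is at most $1$. Wires with no common node are *disjoint*. With positive probability the following holds:

- if $d\ge2$, no two disjoint wires come within $20$ of each other at the same height;
- if $d=1$, no three disjoint wires come pairwise within $20$ at the same height;
- the homes of distinct pigeons, and those of distinct holes, are more than $20$ apart.

To see this, it suffices to check distance $21$ at integer heights. The positions of disjoint wires are independent, with densities at most $(2/N)^d$. For $d\ge2$ the third property follows from the first, and the failure probability is at most $(N+1)(n+1)^4(84/N)^d$. For $d=1$ it is at most $(N+1)(n+1)^6(84/N)^2+80(n+1)^2/N$. Both are less than $1$.

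Fix such homes, and label the holes so that $z'_0$ has the largest first coordinate.

Let $Z_x(\tau)$ be the set of positions of the wires $(p,x(p))$. If $d=1$, sort these positions, with multiplicity, as $s_1\le\dots\le s_n$, and replace $s_i$ by $\max\{s_i,s_{i-1}+4\}$ for $i\ge2$. Since $s_{i+2}-s_i>20$, the new positions are at least $4$ apart. So for every $d$, the points of $Z_x(\tau)$ are at least $4$ apart and move at speed at most $1$.

• *Bubbles.* Define $\beta:\mathbb R^d\to[-1,1]^m$ by
$$\beta(u):=\bigl(-(2-|u|)_+\,u,\ \min\{2|u|-1,\,1\}\bigr).$$
This map is $2$-Lipschitz, satisfies $|\beta|\ge1/3$, and equals $\mathbf e:=(0,\dots,0,1)$ when $|u|\ge2$. For a set $Z$ of points at least $4$ apart, let $\beta_Z(u):=\beta(u-z)$ if $u$ is within $2$ of some $z\in Z$, and $\beta_Z(u):=\mathbf e$ otherwise.

• *The field.* Let $Z'$ be the set of homes of all $n+1$ holes. For $u_1\ge0$ put
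$$\psi(u,\tau):=\begin{cases}\beta_{Z_x(\tau)}(u),&0\le\tau\le N,\\ (N+1-\tau)\,\beta_{Z_x(N)}(u)+(\tau-N)\,\beta_{Z'}(u),&N\le\tau\le N+1.\end{cases}$$

We close up the wires with a mirror image of the identity matching. Let $\bar\tau$ be the point of $[0,N]$ nearest to $\tau$, and let $s$ be the distance from $\tau$ to $[0,N+1]$. At all remaining points put
$$\psi(u,\tau):=\beta_{Z_{\mathrm{id}}(\bar\tau)}(|u_1|+s,u_2,\dots,u_d),$$
except that $\psi(u,\tau):=\beta(u-z'_0)$ when $\tau\ge N+1$ and $|u-z'_0|\le2$. On this exceptional set the displayed formula would give $\mathbf e$, by the choice of hole $0$.

The pieces agree on their common boundaries, so $\psi$ is $4$-Lipschitz. Also $|\psi|\ge1/3$, except possibly where $N<\tau<N+1$ and $u$ is within $2$ of the home of the empty hole.

• *The nodes of a point.* Suppose $u_1\ge0$ and $0\le\tau\le N$. Then $\psi(u,\tau)$ depends only on which of the wires passing within $10$ of $u$ at height $\tau$ are used by $x$. No three of these wires are disjoint, so by König's theorem two nodes cover them all. Assign these two nodes to the point.

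If $N<\tau<N+1$ and $u$ is within $2$ of the home of a hole, assign that hole and any other node. Everywhere else $\psi$ does not depend on $x$, and we assign arbitrary nodes. In all cases, if neither node is the empty hole, their partners determine $\psi$ and $|\psi|\ge1/3$.

• *The boundary.* Translate $(z'_0,0)$ to the origin, and write $p=(u,\tau)$. For $|p|\ge5N$ we now have $\psi(p)=\beta(u)$ if $\tau>0$, and $\psi(p)=\mathbf e$ otherwise. Let $\chi(p)$ clip each coordinate of $p$ to $[-1,1]$, and let $\alpha$ be $|p|-5N$ clipped to $[0,1]$. Put
$$\bar\psi:=(1-\alpha)\psi-\alpha\chi.$$
This field is again $4$-Lipschitz. We check that $|\bar\psi|\ge1/3$ when $|p|\ge5N$. There, in each of the first $d$ coordinates, the two terms never have opposite signs.

- If $|u|\ge1$, one of the first $d$ coordinates has absolute value at least $\alpha$, and the last coordinate is at least $1-2\alpha$.
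- If $|u|<1$ and $\tau<0$, the last coordinate is $1$.
- If $|u|\le1/3$ and $\tau>0$, the last coordinate is at most $-1/3$.
- If $1/3<|u|<1$ and $\tau>0$, one of the first $d$ coordinates has absolute value at least $1/3$.

• *Scaling.* Let $\varphi_x(c):=\bar\psi(p)$, where $p:=8m^{3/2}(5N+1)\,c$. Its coordinates are $O(m^{3/2}N)$-Lipschitz. The maximum in (5) is the same over $A$ as over $C$.

If $|p|\le5N+1$, then $\|c\|\le1/(8m)$, so $C$ contains the ball of radius $1/(8m)$ around $c$. The maximum is then at least $1/(24m)$. If $|p|>5N+1$, then
$$\varphi_x(c)\cdot(0-c)=\chi(p)\cdot c\ge|c|\ge\frac1{8m^{3/2}}.$$
This proves (5). $\square$

### A.2 Polynomial Time: Proof of Theorem 2(ii)

The proof of (3) used only two facts about the points $y_j\in C$: each depends only on $F_1,\dots,F_{j-1}$, and together they admit a $\lambda$ satisfying (1). We obtain such points from the central-cut ellipsoid method (Grötschel, Lovász, and Schrijver 1988, Theorem 3.2.1). Given a separation oracle for a closed convex subset of the unit ball, and $\omega>0$, this deterministic method makes $\mathrm{poly}(m,\log(1/\omega))$ calls and runs in oracle-polynomial time. It ends with an accepted point, or with an ellipsoid of volume at most $\omega$ that contains the set.

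Let $\rho$ be the first power of $2$ above $10/\varepsilon$, and let $\omega:=(4m^2\rho)^{-m}$, which is less than $\rho^{-m}\mathrm{vol}(C)$. Let $J$ be the bound on the number of calls.

Answer a call outside $C$ with a violated inequality. Let $y_j$ be the $j$th call inside $C$. If $F_j=0$, stop and put $\lambda_j=1$. Otherwise answer with the cut $F_j\cdot(x-y_j)\ge0$.

If we never stop, the subset of $C$ that satisfies all the cuts has volume at most $\omega$. The proof of Lemma 1 then gives a $\lambda$ supported on the levels reached, and it can be computed by linear programming. The state takes $O(Jm\log(m\rho))$ bits in binary. All draws have rational probabilities of polynomial length, so they take polynomial expected time. $\square$

### A.3 Trading Memory for Periods

**Proposition 13.** *Fix $m$ and $0<\delta<1$. For all small $\varepsilon$ there is a stationary procedure with at most $\varepsilon^{-\delta}$ bits that is $\varepsilon$-calibrated from time $\varepsilon^{-O(m/\delta)}$.*

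**Proof.** Let $\rho:=10/\varepsilon$ and $b:=\varepsilon^{-\delta/2}$. Every convex body contains an ellipsoid with at least $m^{-m}$ of its volume. By the net theorem of Haussler and Welzl (1987), applied to open ellipsoids, every convex body therefore contains $k=O_m(b\log b)$ points that meet the interior of each convex subset of relative volume at least $1/b$.

At level $j$ use such a set of points for $C_j$, with one vector and one account per point, and apply all $k$ cuts. If one of the vectors is zero, put all the weight on its point. Otherwise none of the points is interior to $C_{j+1}$, so $\mathrm{vol}(C_{j+1})<\mathrm{vol}(C_j)/b$. Stop if the volume reaches zero. Thus (2), and hence (1), holds with $J=O(m/\delta)$ levels.

Use the weights $\theta_j:=(k\rho^2)^{J-j}$, and let an update reset all accounts at later levels. Claims (a)–(c) hold unchanged for $t\ge(k\rho^2)^J$. The memory is $O(kJm\log\rho)$ bits. $\square$
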